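\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,lmodern}
\usepackage{hyperref}

\title[The largest hole of two-dimensional Coulomb gases]{A note on the largest hole of two-dimensional Coulomb gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dC}{\mathbb{C}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dS}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\IND}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\begin{abstract}
  We study the largest disc that a two-dimensional Coulomb gas leaves empty.
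  Its radius was known at first order in the determinantal case. We prove
  that on the sphere, at every inverse temperature $0<\beta\leq2$, this radius
  has Gumbel fluctuations, and that the number of large holes is
  asymptotically Poisson. The centering is expressed through the probability
  of a single hole. For $\beta=2$ it is explicit, and the Gumbel law also
  holds in the bulk of the complex Ginibre ensemble. The proof starts from
  Kostlan's integration over the angles, which we combine with Berndtsson's
  convexity theorem and a change of variables near the rim of the hole.
\end{abstract}

\maketitle

\section{Introduction}

Place $n$ equal charges $x_1,\ldots,x_n$ on the round sphere $\dS=\dS_n$ of
area $\pi n$, with joint density proportional to
\begin{equation}\label{eq:gas}
  \prod_{1\leq j<k\leq n}\|x_j-x_k\|^\beta,
\end{equation}
where $\|\cdot\|$ is the norm of $\dR^3$ and the inverse temperature $\beta>0$
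is fixed. By rotation invariance, the mean number of particles per unit area
is $1/\pi$. The \emph{chart at} a point $x\in\dS$ is a stereographic
coordinate $z$ that vanishes at $x$ and in which the metric reads
$|dz|/(1+|z|^2/n)$. In such a chart, the density of the gas with respect to
the Lebesgue measure of $\dC^n$ is proportional to
\begin{equation}\label{eq:chart}
  |\Delta(z)|^\beta\prod_{j=1}^ne^{-Q(z_j)},
  \qquad \Delta(z):=\prod_{j<k}(z_j-z_k),
  \qquad Q(z):=D\log\Bigl(1+\frac{|z|^2}{n}\Bigr),
\end{equation}
with $\theta:=\beta/2$ and $D:=\theta(n-1)+2$. Seen from any of its points,
the system is thus a planar Coulomb gas in a radial field, and
$Q(z)\to\theta|z|^2$ as $n\to\infty$.

We write $d$ for the geodesic distance, $B(x,s)$ for the open cap of center
$x$ and radius $s$, and $|E|$ for the area of a set $E$. Let
\[
\rho(x):=\min_jd(x,x_j),\qquad V_s:=\{x\in\dS:\rho(x)>s\},
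\qquad H(s):=\dP(\rho(x)>s).
\]
The \emph{hole probability} $H(s)$ does not depend on $x$. Given an open window
$W\subset\dS$, our object is the radius of the largest hole centered in $W$,
\[
R_W:=\sup_{x\in W}\rho(x).
\]
For $W=\dS$ it is the covering radius of the configuration. To count holes, we
denote by $N_s$ the largest number of points of $V_s\cap W$ at mutual
distances greater than $1$. Thus $R_W\leq s$ exactly when $N_s=0$.

\begin{remark}[Random matrices]
  For $\beta=2$, the gas \eqref{eq:chart} is the spherical ensemble, that is,
  the spectrum of $\sqrt n\,A^{-1}B$ where $A$ and $B$ are independent
  matrices with i.i.d.\ standard complex Gaussian entries \cite{Kri}. As
  $n\to\infty$ it converges locally to the infinite Ginibre process, which
  also describes the bulk of the spectrum of $A$.
\end{remark}

In dimension one, the size of the largest gap of the CUE and of the GUE was
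found by Ben Arous and Bourgade \cite{BAB}, and its Gumbel fluctuations by
Feng and Wei \cite{FW}. In dimension two, the case of independent points goes
back to Hall and Janson \cite{Hal,Jan}. For the gas \eqref{eq:gas} with
$\beta=2$, Alishahi and Zamani \cite{AZ} obtained the first order, which in our
units is $R_\dS\sim(4\log n)^{1/4}$. For the Ginibre ensemble, Otto \cite{Ott}
and Lopatto and Otto \cite{LO} studied a related statistic, the largest
distance from a particle to its nearest neighbor, and found the same size. We
know of no limit law for $R_W$, even when $\beta=2$. When $\beta\neq2$, local
laws hold at all temperatures \cite{AS} and a fluid phase has recently been
established at small $\beta$ \cite{BL}. The present question, however, requires
a control up to a factor $1+o(1)$ of events of probability about $1/n$.

We determine the limit law for all $0<\beta\leq2$. Our starting point is the
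identity of Kostlan \cite{Kos}, with which Chafaï and Péché \cite{CP} proved
that the outermost particle of a radial determinantal gas has Gumbel
fluctuations. We use it around every point of the sphere. Independence of the
moduli is special to $\beta=2$, but a convexity property holds for every
$\beta$, and it suffices to estimate the cost of opening a hole.

\begin{theorem}[Layered structure]\label{th:layers}
  Let $\beta>0$. In any chart, the variables $y_j:=\log|z_j|^2$ have joint
  density proportional to
  \[
  \exp\Bigl(\Psi(y)-\sum_{j=1}^nq(y_j)\Bigr),
  \qquad q(y):=D\log(1+e^y/n)-y,
  \]
  where $\Psi:\dR^n\to\dR$ is convex. For every increasing Lipschitz map
  $T:\dR\to\dR$ with $T'>0$ almost everywhere, setting $u(y):=T(y)-y$, we have
  \begin{multline}\label{eq:push}
    \log\dP\bigl(y_j\in T(\dR)\text{ for all }j\bigr)\\
    \geq-n\,\dE\bigl[q(T(y_1))-q(y_1)-q'(y_1)u(y_1)+u'(y_1)-\log T'(y_1)\bigr].
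  \end{multline}
  If $\beta=2$ and $0\leq s\leq\pi\sqrt n/2$, then with $\mathsf b_k$ of law
  $\mathrm{Beta}(k,n+1-k)$,
  \begin{equation}\label{eq:kostlan}
    H(s)=\prod_{k=1}^n\dP\bigl(\mathsf b_k>\sin^2(s/\sqrt n)\bigr).
  \end{equation}
\end{theorem}

The formula \eqref{eq:kostlan} is known \cite{Kos,AZ}, and the convexity is
Hardy's theorem on integral means in several variables. The argument is short,
so we give it now.

\begin{proof}[Proof of Theorem \ref{th:layers}]
  Integration over the angles gives the announced density with
  \[
  e^{\Psi(y)}=\frac1{(2\pi)^n}\int_{[0,2\pi]^n}
  \bigl|\Delta(e^{y_1/2+i\omega_1},\ldots,e^{y_n/2+i\omega_n})\bigr|^\beta d\omega.
  \]
  An average of functions with plurisubharmonic (psh) logarithm has a psh
  logarithm, and a psh function of the moduli alone is convex in their
  logarithms. Hence $\Psi$ is convex. It grows at most linearly, so it is
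  Lipschitz.

  Write $Ty:=(T(y_1),\ldots,T(y_n))$. By a change of variables, the
  probability in \eqref{eq:push} equals
  \[
  \dE\exp\Bigl(\Psi(Ty)-\Psi(y)-\sum_j\bigl[q(T(y_j))-q(y_j)-\log T'(y_j)\bigr]\Bigr).
  \]
  Now apply Jensen's inequality, the bound
  $\Psi(Ty)-\Psi(y)\geq\sum_j\partial_j\Psi(y)u(y_j)$, and the identity
  $\dE[(\partial_j\Psi(y)-q'(y_j))u(y_j)]=-\dE u'(y_j)$. This last integration
  by parts is legitimate because the log-density and $u$ are Lipschitz and
  $y_j$ has exponential tails. We obtain \eqref{eq:push}.

  For $\beta=2$, distinct monomials of $\Delta$ are orthogonal, so $e^\Psi$ is
  the permanent of the matrix $(e^{(k-1)y_j})_{j,k}$. The numbers
  $|z_j|^2/(n+|z_j|^2)=\sin^2(d(x,x_j)/\sqrt n)$ are therefore distributed, up
  to their order, as independent copies of $\mathsf b_1,\ldots,\mathsf b_n$.
\end{proof}

Our main result is proved in Section \ref{se:main}. The window may be the whole
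sphere, or it may grow arbitrarily slowly with $n$.

\begin{theorem}[Largest hole]\label{th:main}
  Let $0<\beta\leq2$. Consider a sequence of open windows $W\subset\dS_n$ such
  that $|W|\to\infty$ and such that the points within distance $3$ of
  $\partial W$ form a set of area $o(|W|)$. Set
  \[
  r:=\Bigl(\frac8\beta\log|W|\Bigr)^{1/4},\qquad \kappa:=\frac\beta2\,r^3,
  \]
  and let $b$ be the unique solution of
  \begin{equation}\label{eq:b}
    \frac{\kappa^2}{4\pi}\,|W|\,H(b)=1.
  \end{equation}
  Then $b=r+O(r^{-1}\log r)$, and for every $t\in\dR$ the number $N_{b+t/\kappa}$
  converges in distribution to the Poisson law of mean $e^{-t}$. In particular
  \[
  \dP\bigl(\kappa(R_W-b)\leq t\bigr)\longrightarrow e^{-e^{-t}},
  \]
  and $R_W/r\to1$ in probability.
\end{theorem}

For $\beta=2$, the product \eqref{eq:kostlan} makes the equation \eqref{eq:b}
explicit. The freedom in the choice of $W$ then lets us pass from the sphere to
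the plane, which is done in Section \ref{se:ginibre}.

\begin{theorem}[Ginibre ensemble]\label{th:ginibre}
  Let $\lambda_1,\ldots,\lambda_m$ be the eigenvalues of an $m\times m$ matrix
  with i.i.d.\ complex Gaussian entries of mean $0$ and variance $1$. Fix
  $0<a<1$, and set
  \[
  R_m:=\sup_{|z|<a\sqrt m}\ \min_j|z-\lambda_j|,
  \qquad r_m:=\bigl(4\log(\pi a^2m)\bigr)^{1/4}.
  \]
  Let $b_m>0$ be the solution of
  \[
  \frac{a^2m\,r_m^6}{4}\prod_{k=1}^\infty
  \Bigl(e^{-b_m^2}\sum_{j=0}^{k-1}\frac{b_m^{2j}}{j!}\Bigr)=1.
  \]
  Then for every $t\in\dR$,
  \[
  \lim_{m\to\infty}\dP\bigl(r_m^3(R_m-b_m)\leq t\bigr)=e^{-e^{-t}}.
  \]
\end{theorem}

\subsection*{The rim of a large hole}

Here is the picture behind Theorem \ref{th:main}. A hole of radius $s$ has
probability about $e^{-\theta s^4/4}$, as predicted in \cite{JLM}, so the
expelled charges press on its rim with total force $\theta s^3\approx\kappa$.
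We show that this force is asymptotically deterministic and isotropic, whatever
the gas does away from the hole. At scale $1/\kappa$, the particles closest to
the rim then form a Poisson process, and the set of admissible centers is a
cell of a Poisson line tessellation, as it is for independent points
\cite{Hal}. The factor $\kappa^2/(4\pi)$ in \eqref{eq:b} is the number of cells
per unit area.

No decay of correlations is used. Instead we lower the radius by
$20\kappa^{-1}\log r$. Holes then become numerous enough for a Poincaré
inequality to make their total weight deterministic, and the description of the
rim carries this information back to the radius $b$.

\subsection*{Comments and open problems}

For $\beta<2$ the theorem reduces the centering to the function $H$, which we
estimate only up to a factor $e^{O(r^2\log r)}$. An expansion of $\log H$ down
to its constant term would make $b$ explicit. For $\beta=2$, expansions of hole
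probabilities can be found in \cite{For,Cha}.

The case $\beta>2$ remains open. The restriction comes from Lemma
\ref{le:conc}, where $(2-\beta)\log|\Delta|$ has to be psh. We also leave open
the gas with $\beta<2$ in a confining potential on the plane, where a hole away
from the origin has no radial symmetry.

\section{Proof of Theorem \ref{th:main}}\label{se:main}

In this section $0<\theta\leq1$. Positive constants $c,C$ and the implied
constants may depend on $\beta$, on $t$, and on the data declared fixed in each
statement. Since $\pi n\geq|W|=e^{\theta r^4/4}$, we have $r^p/n\to0$ for every
$p$. In a chart, the geodesic distance is at most the Euclidean one. On
$\{|z|\leq30r\}$ they differ by $O(r^3/n)$, and the area form is
$(1+O(r^2/n))\,d^2z$.

Fix the chart at a point $x$. For a positive function $a$ on the circle, let
$A(a)$ be the event that there is no particle in $\{|z|\leq a(\arg z)\}$. Thus
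\begin{equation}\label{eq:sprime}
  \{\rho(x)>s\}=A(s'),\qquad s':=\sqrt n\tan(s/\sqrt n)=s+O(r^3/n)
  \quad\text{for }s\leq2r.
\end{equation}
Let $\cG_x$ be the $\sigma$-field generated by the set of particles lying
outside $\{|z|<3r\}$. The mean of a function $v$ on the circle is written
$\bar v$.

We deduce the theorem from four lemmas, whose proofs come afterwards.

\begin{lemma}[Concentration]\label{le:conc}
  If $F:\dS^n\to\dR$ is Lipschitz and symmetric, and $g:\dS\to\dR$ is
  Lipschitz, then
  \begin{align}
    \Var F&\leq\frac1{4\theta}\,\dE|\nabla F|^2,\label{eq:poincare}\\
    \log\dE\,e^{-\sum_jg(x_j)}&\leq-\frac1\pi\int_\dS g
    +\frac1{8\pi\theta}\int_\dS|\nabla g|^2.\label{eq:berman}
  \end{align}
\end{lemma}

\begin{lemma}[Cost of a hole]\label{le:cost}
  Fix a Lipschitz function $v$ on the circle. Uniformly for $|s-r|\leq2$,
  \begin{align}
    \log\dP(A(s))&=-\theta s^4/4+O(r^2\log r),\label{eq:one}\\
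    \log\dP(A(s+v))&\leq-\theta s^4/4-\theta s^3\bar v+O(r^2).\label{eq:shape}
  \end{align}
  If $r$ is large, $|s-r|\leq1$ and $1/2\leq d(x,y)\leq11r$, then
  \begin{equation}\label{eq:two}
    \dP(\rho(x)>s,\ \rho(y)>s)\leq e^{-r^2}H(s).
  \end{equation}
\end{lemma}

\begin{lemma}[Moving the rim]\label{le:rim}
  Fix a Lipschitz function $v$ on the circle and $K>0$. Uniformly for
  $|s-r|\leq2$, real $\tau$ with $|\tau|\leq K\kappa^{-1}\log r$, and
  $G\in\cG_x$,
  \[
  \dP(A(s+\tau v)\cap G)=(1+o(1))\,e^{-\kappa\tau\bar v}\,\dP(A(s)\cap G)
  +O(e^{-r^2/4})\,\dP(A(s)).
  \]
\end{lemma}

\begin{lemma}[Set of centers]\label{le:cell}
  For $|s_1-r|\leq1$, let $F_x:=1/|V_{s_1}\cap B(x,1)|$ if $V_{s_1+1/\kappa}$
  meets $B(x,1)$, and $F_x:=0$ otherwise. Then $F_x\leq C\kappa^2$ and,
  uniformly in $s_1$, $x$ and $G\in\cG_x$,
  \[
  \dE\bigl[F_x\IND_G\mid\rho(x)>s_1\bigr]
  =\frac{\kappa^2}{4\pi e}\Bigl(\dP\bigl(G\mid\rho(x)>s_1\bigr)+o(1)\Bigr).
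  \]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:main}]
  The function $H$ decreases continuously and strictly from $1$ to $0$, so $b$
  is well defined for large $r$. Since $\log|W|=\theta r^4/4$, the estimates
  \eqref{eq:sprime} and \eqref{eq:one} give $b=r+O(r^{-1}\log r)$. Set
  \[
  s:=b+\frac t\kappa,\qquad s_1:=s-\frac1\kappa,\qquad
  s_0:=b-\frac{20\log r}{\kappa},\qquad N:=N_s.
  \]
  Lemma \ref{le:rim} with $v=1$, together with \eqref{eq:sprime} and
  \eqref{eq:b}, shows that uniformly for $|\sigma-b|\leq21\kappa^{-1}\log r$
  and $G\in\cG_x$,
  \begin{gather}
    |W|\,H(\sigma)=(1+o(1))\,\frac{4\pi}{\kappa^2}\,e^{-\kappa(\sigma-b)},\label{eq:tail}\\
    \dP(G\mid\rho(x)>\sigma)=\dP(G\mid\rho(x)>s_0)+o(1).\label{eq:forget}
  \end{gather}

  \emph{Step 1: holes are small clusters, far apart.} Let $W^+$ be the
  $2$-neighborhood of $W$. Let $\cE$ be the event that there are no
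  $x\in V_{s_0}\cap W^+$ and $y\in V_{s_0}$ with $1\leq d(x,y)\leq10r$. The
  function $\rho$ is $1$-Lipschitz. So if $\cE$ fails, the pairs $(x,y)$ of
  points of $V_{s_0-1/\kappa}$ with $d(x,W)\leq3$ and $1/2\leq d(x,y)\leq11r$
  form a set of measure at least $c\kappa^{-4}$. By \eqref{eq:two} and
  \eqref{eq:tail}, this measure has expectation at most $r^{C}e^{-r^2}$. Hence,
  for large $r$,
  \begin{equation}\label{eq:good}
    \dP(\cE^c)\leq e^{-r^2/2}.
  \end{equation}
  On $\cE$, the relation $d(x,y)<1$ splits $V_{s_0}\cap W^+$ into clusters at
  mutual distances greater than $10r$, and $N$ is the number of clusters that
  meet $V_s\cap W$.

  Define $N^x$ like $N$, after removing from $W$ the points within distance
  $5r$ of $x$. This variable is $\cG_x$-measurable. On $\cE$, if
  $x\in V_{s_0}\cap W^+$, then $N^x=N-1$ when the cluster of $x$ meets
  $V_s\cap W$, and $N^x=N$ otherwise. For an integer $k\geq0$, put
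  \[
  p_k:=\frac1{|W|}\int_W\dP\bigl(N^x=k\mid\rho(x)>s_0\bigr)\,dx.
  \]
  We are going to evaluate $p_k$ in two ways.

  \emph{Step 2: concentration at the lower radius.} Let
  $f(\sigma):=\min(1,\kappa(\sigma-s_0)_+)$ and
  \[
  U:=\int_Wf(\rho(x))\,dx=\int_0^1|V_{s_0+u/\kappa}\cap W|\,du.
  \]
  By \eqref{eq:tail}, both $\dE U$ and $|W|H(s_0)$ are of order
  $r^{20}\kappa^{-2}$, that is $r^{14}$. The function $U$ is symmetric and
  Lipschitz. Almost everywhere, its gradient in $x_j$ has norm at most
  $\kappa a_j$, where $a_j$ is the area of the set of $x\in W$ whose nearest
  particle is $x_j$ and which satisfy $s_0<\rho(x)\leq s_0+1/\kappa$. We have
  $a_j\leq Cr^2$ and $\sum_ja_j\leq|V_{s_0}\cap W|$. Thus \eqref{eq:poincare}
  gives
  \begin{equation}\label{eq:U}
    \Var U\leq C\kappa^2r^2|W|H(s_0)=O(r^{22})=o\bigl((\dE U)^2\bigr).
  \end{equation}
  With \eqref{eq:good} and the Cauchy--Schwarz inequality, we also get
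  $\kappa^2\dE[U\IND_{\cE^c}]\to0$.

  \emph{Step 3: holes of radius $s$.} Let $F_x^W$ be equal to the variable
  $F_x$ of Lemma \ref{le:cell} if $V_s\cap W$ meets $B(x,1)$, and to $0$
  otherwise. On $\cE$, the integral of $\IND_{x\in V_{s_1}}F^W_x$ over a
  cluster is $1$ if the cluster meets $V_s\cap W$, and $0$ if it does not.
  Therefore, on $\cE$,
  \begin{equation}\label{eq:count}
    N=\int_{V_{s_1}\cap W^+}F^W_x\,dx,\qquad
    (k+1)\IND_{N=k+1}=\int_{V_{s_1}\cap W^+}F^W_x\,\IND_{N^x=k}\,dx.
  \end{equation}
  Since $\kappa^2|W|H(s_1)=O(1)$, the first identity gives
  $\dE[N\IND_\cE]=O(1)$. In particular $N$ is tight.

  Take expectations in the second identity. By the assumption on $W$, the
  points $x$ within distance $2$ of $\partial W$ contribute $o(1)$. The other
  points of $W^+$ lie in $W$ and satisfy $F_x^W=F_x$. Their contribution on
  $\cE^c$ is at most $C\kappa^2\dE[U\IND_{\cE^c}]=o(1)$, because
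  $f(\rho(x))=1$ on $V_{s_1}$. Using Lemma \ref{le:cell}, then
  \eqref{eq:forget} and \eqref{eq:tail}, we find
  \begin{equation}\label{eq:first}
    (k+1)\dP(N=k+1)=\frac{\kappa^2}{4\pi e}\,|W|H(s_1)\,p_k+o(1)=e^{-t}p_k+o(1).
  \end{equation}

  \emph{Step 4: holes of radius $s_0$.} By \eqref{eq:forget},
  \[
  \dE\int_Wf(\rho(x))\IND_{N^x=k}\,dx=(p_k+o(1))\,\dE U.
  \]
  On $\cE$, the points $x\in V_{s_0}\cap W$ with $N^x\neq N$ lie in $N$
  clusters, each of area at most $\pi$. The left-hand side thus differs from
  $\dE[U\IND_{N=k}]$ by at most $\pi\dE[N\IND_\cE]+\dE[U\IND_{\cE^c}]=O(1)$.
  Dividing by $\dE U$ and using \eqref{eq:U}, we obtain $p_k=\dP(N=k)+o(1)$.

  Combined with \eqref{eq:first}, this shows that every limit law $\mu$ of $N$
  satisfies $(k+1)\mu(k+1)=e^{-t}\mu(k)$ for all $k\geq0$. This recursion,
  familiar from the Chen--Stein method \cite{Che}, characterizes the Poisson
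  law of mean $e^{-t}$.
\end{proof}

Lemma \ref{le:conc} is not new in spirit. The bound \eqref{eq:berman} is due to
Berman \cite{Ber}, and a Poincaré inequality for the Ginibre ensemble was
obtained by Chafaï \cite{Chf} from a $\bar\partial$ estimate. To fix the
constants, we derive both bounds from the following theorem of Berndtsson
\cite[Theorem 1.1]{Brn}. Let $\phi(\tau,w)$ be psh on $\Omega\times\dC^n$, where
$\Omega\subset\dC$ is a domain, and let $K_\tau$ be the Bergman kernel of the
space of entire functions in $L^2(\dC^n,e^{-\phi(\tau,\cdot)})$. Then
$\log K_\tau(w,w)$ is psh in $(\tau,w)$, or identically $-\infty$.

\begin{proof}[Proof of Lemma \ref{le:conc}]
  Let $\Phi_t$ be a symmetric real function on $\dS^n$, jointly continuous in
  the configuration and in $t$, which runs over an interval. Assume that in a
  chart, $\sum_jQ(z_j)+\Phi_{\Re\tau}(z)$ is psh in $(\tau,z)$. We claim that
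  \begin{equation}\label{eq:prekopa}
    t\mapsto\log\dE\,e^{-\Phi_t}\quad\text{is concave.}
  \end{equation}
  Let $w\in\dC^n$ be the elementary symmetric functions of $z$, and set
  \[
  \phi:=\sum_jQ(z_j)+\Phi_{\Re\tau}(z)+(1-\theta)\log|\Delta(z)^2|.
  \]
  As a function of $(\tau,w)$, the sum of the first two terms is continuous,
  and psh off the discriminant locus, hence psh. The last term is psh since
  $\Delta^2$ is a polynomial in $w$ and $\theta\leq1$. The complex Jacobian of
  $z\mapsto w$ is $\pm\Delta$, so the measure $e^{-\phi}dw$ corresponds to
  $|\Delta|^\beta e^{-\sum Q(z_j)-\Phi}dz$. In each variable $z_j$ this density
  is of order $|z_j|^{-4}$ at infinity. The only square integrable entire
  functions are therefore the constants, and $1/K_\tau$ is proportional to
  $\dE e^{-\Phi_{\Re\tau}}$. A subharmonic function of $\Re\tau$ alone is
  convex, which proves \eqref{eq:prekopa}.

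  By approximation, we may assume that $F$ and $g$ are smooth. For
  $\varepsilon>0$, let
  \[
  \gamma:=\varepsilon+\sum_j\frac{|\partial_jF|^2}{\partial\bar\partial Q(z_j)}
  =\varepsilon+\frac n{4D}|\nabla F|^2,
  \qquad \Phi_t:=tF+\frac{t^2}2\gamma.
  \]
  At $\Re\tau=0$, the complex Hessian of $\sum_jQ(z_j)+\Phi_{\Re\tau}$ has the
  block $\mathrm{diag}(\partial\bar\partial Q(z_j))$ in $z$, with Schur
  complement $\varepsilon/4$. The Hessian extends to a smooth form over the
  compact manifold $\dS^n$, so it stays positive for small $|\Re\tau|$. The
  second derivative of \eqref{eq:prekopa} at $0$ gives $\Var F\leq\dE\gamma$.
  Since $D\geq\theta n$, letting $\varepsilon\to0$ yields \eqref{eq:poincare}.

  For \eqref{eq:berman}, call a continuous function $\varphi$ on $\dS$
  admissible if $Q+\varphi$ is subharmonic, and consider the Monge--Ampère
  energy
  \[
  \mathsf E(\varphi):=\frac1{\pi n}\int_\dS\varphi-\frac1{8\pi D}\int_\dS|\nabla\varphi|^2.
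  \]
  We use two standard facts.
  \begin{itemize}
  \item There is a largest admissible $\varphi_1\leq g$, and the Riesz measure
    of $Q+\varphi_1$ is carried by $\{\varphi_1=g\}$ \cite{BB}. As $\mathsf E$
    is concave, with derivative at $\varphi_1$ proportional to this measure,
    it follows that $\mathsf E(g)\leq\mathsf E(\varphi_1)$.
  \item There is a continuous path $(\varphi_t)_{0\leq t\leq1}$ from $0$ to
    $\varphi_1$, the weak geodesic, such that $Q+\varphi_{\Re\tau}$ is psh in
    $(\tau,z)$, $|\varphi_t|\leq t\|\varphi_1\|_\infty$, and
    $\mathsf E(\varphi_t)=t\,\mathsf E(\varphi_1)$ \cite[Section 6]{BBGZ}.
  \end{itemize}
  By \eqref{eq:prekopa}, $h(t):=\log\dE e^{-\sum_j\varphi_t(x_j)}$ is concave,
  and $h(0)=0$. For fixed $n$ and $t\to0$,
  \[
  t\,h(1)\leq h(t)=-\frac1\pi\int_\dS\varphi_t+O(t^2)
  \leq-n\,\mathsf E(\varphi_t)+O(t^2)=-nt\,\mathsf E(\varphi_1)+O(t^2).
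  \]
  Hence $\log\dE e^{-\sum_jg(x_j)}\leq h(1)\leq-n\,\mathsf E(g)$, and
  $D\geq\theta n$ gives \eqref{eq:berman}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:cost}]
  If $g$ is supported in a region, the probability that this region is empty
  is at most $\dE e^{-\sum_jg(x_j)}$. We bound this by \eqref{eq:berman}. The
  Dirichlet integral is conformally invariant, and replacing the area form by
  $d^2z$ costs $O(r^6/n)$ in the computations below.

  Let $a:=s+v$ and $g(z):=\theta s^2(1-|z|^2/a(\arg z)^2)_+$. In polar
  coordinates,
  \[
  \frac1\pi\int g\,d^2z=\frac{\theta s^2}2\,\overline{a^2}
  =\frac{\theta s^4}2+\theta s^3\bar v+O(r^2),
  \qquad
  \frac1{8\pi\theta}\int|\nabla g|^2\,d^2z
  =\frac{\theta s^4}4\Bigl(1+\overline{(a'/a)^2}\Bigr).
  \]
  Since $a'/a=O(1/r)$, this proves \eqref{eq:shape}. The case $v=0$ is the
  upper bound in \eqref{eq:one}.

  For the lower bound, apply \eqref{eq:push} to the map defined by
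  $e^{T(y)}=\max(e^y,s^2+e^y/s^2)$, whose range is $(\log s^2,\infty)$. Write
  $\sigma=e^y$. The map is the identity for $\sigma\geq\sigma_*$, where
  $\sigma_*:=s^2/(1-s^{-2})=s^2+O(1)$. For $\sigma<\sigma_*$ we have
  $y\leq T(y)\leq\log\sigma_*$ and $T'(y)=\sigma/(s^4+\sigma)\leq1$. Moreover
  $0\leq q''(y)\leq(D/n)e^y$, and the intensity of the points $|z_j|^2$ is
  $(1+\sigma/n)^{-2}d\sigma\leq d\sigma$. Consequently
  \begin{align*}
    -\log\dP(A(s))
    &\leq\int_0^{\sigma_*}\Bigl[\frac Dn\Bigl(\sigma_*-\sigma-\sigma\log\frac{\sigma_*}\sigma\Bigr)
    +\log\Bigl(1+\frac{s^4}\sigma\Bigr)\Bigr]d\sigma\\
    &=\frac Dn\,\frac{\sigma_*^2}4+O(r^2\log r)=\frac{\theta s^4}4+O(r^2\log r).
  \end{align*}

  Finally, for \eqref{eq:two}, choose the chart at $x$ so that $y$ has a real
  coordinate $\delta\in[1/2,12r]$. The Euclidean discs of radius $s$ around $0$
  and $\delta$ lie in the two caps. Take
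  \[
  g(z):=\theta\max\bigl(0,\ s^2-|z|^2,\ s^2-|z-\delta|^2\bigr).
  \]
  This function is symmetric about the line $\Re z=\delta/2$, so
  \begin{align*}
    \int\Bigl(\frac g\pi-\frac{|\nabla g|^2}{8\pi\theta}\Bigr)d^2z
    &=\frac{2\theta}\pi\int_{|z|<s,\ \Re z<\delta/2}\Bigl(s^2-\frac32|z|^2\Bigr)d^2z\\
    &=\frac{\theta s^4}4+\frac{2\theta}\pi\int_0^{\min(\delta/2,s)}
    \sqrt{s^2-u^2}\,(s^2-2u^2)\,du.
  \end{align*}
  As a function of its upper limit, the last integral increases and then
  decreases. It is at least $cr^3$ when the limit is $1/4$, and it equals
  $\pi s^4/8$ when the limit is $s$. The probability in \eqref{eq:two} is thus
  at most $\exp(-\theta s^4/4-cr^3)$. We conclude with \eqref{eq:one} and
  \eqref{eq:sprime}.
\end{proof}

The next proof relies on a change of variables, a method introduced for
log-gases by Johansson \cite{Joh}, see also \cite{LS}. Its second order term is
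usually controlled by the local energy. Here we make the parameter complex and
use Cauchy's estimates instead.

\begin{proof}[Proof of Lemma \ref{le:rim}]
  Let $\chi$ be a smooth function equal to $1$ on $[1/2,2]$ and supported in
  $(1/4,3)$. Set
  \[
  \psi(z):=\chi(|z|/r)\,v(\arg z)\,\frac z{|z|},\qquad T_\tau(z):=z+\tau\psi(z),
  \quad\tau\in\dC.
  \]
  Then $|\psi|\leq C$ and $\psi$ has Lipschitz constant at most $C/r$. Choose
  $c_0>0$ such that $\tau\psi$ has Lipschitz constant at most $1/2$ for
  $|\tau|\leq c_0r$. For these $\tau$, the map $T_\tau$ is a bi-Lipschitz
  bijection of $\dC$, equal to the identity outside $\{|z|<3r\}$. Denote its
  Jacobian by $J_\tau$. By \eqref{eq:chart}, every event $E$ satisfies
  \begin{equation}\label{eq:change}
    \dP(E)=\dE\bigl[\IND_E(T_\tau z_1,\ldots,T_\tau z_n)\,e^{L_\tau}\bigr],
    \qquad L_\tau:=\beta\Re\ell(\tau)+m(\tau),
  \end{equation}
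  where
  \begin{align*}
    \ell(\tau)&:=\sum_{j<k}\log\Bigl(1+\tau\,\frac{\psi(z_j)-\psi(z_k)}{z_j-z_k}\Bigr),\\
    m(\tau)&:=\sum_j\bigl(Q(z_j)-Q(T_\tau z_j)+\log J_\tau(z_j)\bigr).
  \end{align*}
  In particular $\dE e^{L_\tau}=1$. For real $|\tau|\leq1$, the map $T_\tau$
  sends $\{|z|\leq s\}$ onto $\{|z|\leq s+\tau v(\arg z)\}$. Hence, with $\dP_s$
  and $\dE_s$ denoting conditioning on $A(s)$,
  \begin{equation}\label{eq:ratio}
    \frac{\dP(A(s+\tau v)\cap G)}{\dP(A(s))}=\dE_s\bigl[\IND_Ge^{L_\tau}\bigr]
    \qquad\text{for }G\in\cG_x.
  \end{equation}

  \emph{Step 1: $L_\tau$ is almost linear.} Let $\nu$ be the number of
  particles in $\{|z|<3r\}$. On this disc $|\nabla Q|\leq Cr$ and the second
  derivatives of $Q$ are bounded. So $|m(\tau)|\leq Cr^2\nu$ for
  $|\tau|\leq c_0r$, and $|m''(\tau)|\leq C\nu$ for real $|\tau|\leq1$. Denote by
  $\langle\cdot\rangle$ the average over the circle $|\tau|=c_0r$, and put
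  \[
  Y:=r^2\nu+\log\bigl(1+\langle e^{L_\tau}\rangle\bigr).
  \]
  By Jensen's inequality,
  $\beta\langle(\Re\ell)_+\rangle\leq\langle(L_\tau)_+\rangle+Cr^2\nu\leq CY$.
  The function $\ell$ is holomorphic near the closed disc $|\tau|\leq c_0r$ and
  vanishes at $0$. Its Taylor coefficients therefore satisfy
  \[
  |\ell_k|(c_0r)^k\leq2\langle|\Re\ell|\rangle=4\langle(\Re\ell)_+\rangle\leq CY.
  \]
  Writing $S$ for the derivative of $L_\tau$ at $0$ along the real axis, we get
  \begin{equation}\label{eq:linear}
    |L_\tau-\tau S|\leq\tau^2M\quad\text{for }-1\leq\tau\leq1,
    \qquad\text{where }M:=CY/r^2.
  \end{equation}
  Apply \eqref{eq:berman} to $g(z)=-r^2\min(1,(4-|z|/r)_+)$. This gives
  $\dE e^{r^2\nu}\leq e^{Cr^4}$. As $\dE\langle e^{L_\tau}\rangle=1$, the
  Cauchy--Schwarz inequality yields
  \begin{equation}\label{eq:Y}
    \dE e^{Y/2}\leq e^{Cr^4}.
  \end{equation}

  \emph{Step 2: the slope is deterministic.} By \eqref{eq:one},
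  $\dP(A(s))\geq e^{-r^4}$ for large $r$. With \eqref{eq:Y}, this shows that
  $\dP_s(M>C_1r^2)\leq e^{-r^4}$ for a suitable $C_1$. Next,
  \eqref{eq:ratio}, \eqref{eq:one} and \eqref{eq:shape}, applied to $\pm v$,
  give
  \[
  \dE_se^{L_{\pm1}}\leq\exp\bigl(\mp\kappa\bar v+Cr^2\log r\bigr),
  \]
  where we used $\theta s^3=\kappa+O(r^2)$. By Markov's inequality, outside an
  event $\mathcal B$ with $\dP_s(\mathcal B)\leq e^{-r^2}$ we have
  \[
  M\leq C_1r^2,\qquad L_1\leq-\kappa\bar v+r^{5/2},\qquad L_{-1}\leq\kappa\bar v+r^{5/2}.
  \]
  Since $\pm S\leq L_{\pm1}+M$, these bounds force
  $|S+\kappa\bar v|\leq2r^{5/2}$. For real $|\tau|\leq K\kappa^{-1}\log r$, it
  follows from \eqref{eq:linear} that, outside $\mathcal B$,
  \begin{equation}\label{eq:slope}
    L_\tau=-\kappa\tau\bar v+O(r^{-1/2}\log r).
  \end{equation}

  \emph{Step 3: the exceptional event.} With $\pm$ the sign of $\tau$,
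  \eqref{eq:linear} gives $L_\tau\leq|\tau|(L_{\pm1}+2M)$. From
  $\dE e^{L_{\pm1}}=1$, \eqref{eq:Y} and $\dP(A(s))\geq e^{-r^4}$, we get
  $\dE_se^{(L_{\pm1}+2M)/2}\leq e^{Cr^4}$. Since $4|\tau|\leq1$, Jensen's
  inequality gives
  \[
  \dE_se^{2L_\tau}\leq e^{C|\tau|r^4}\leq e^{Cr\log r}.
  \]
  By the Cauchy--Schwarz inequality,
  $\dE_s[\IND_{\mathcal B}e^{L_\tau}]=O(e^{-r^2/4})$. The same bound holds for
  $e^{-\kappa\tau\bar v}\dP_s(\mathcal B)$. It remains to insert
  \eqref{eq:slope} in \eqref{eq:ratio}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:cell}]
  If $y\in V_{s_1+1/\kappa}\cap B(x,1)$, then $B(y,1/\kappa)\subset V_{s_1}$,
  and this cap meets $B(x,1)$ in an area at least $c\kappa^{-2}$. Thus
  $F_x\leq C\kappa^2$. By this bound and a subsequence argument, it suffices to
  treat sequences of events $G$ for which $\dP(G\mid\rho(x)>s_1)$ is bounded
  away from $0$. We condition on $\{\rho(x)>s_1\}\cap G$ and show that the
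  mean of $F_x/\kappa^2$ tends to $1/(4\pi e)$.

  \emph{Step 1: the limit of $\rho$.} In the chart at $x$, consider the
  $1$-Lipschitz function
  \[
  \xi(w):=\kappa\bigl(\rho(w/\kappa)-s_1\bigr),\qquad w\in\dC.
  \]
  Fix finitely many $w_i\in\dC$ and $t_i\in\dR$, and let
  \[
  v(\omega):=\max\Bigl(0,\ \max_i\bigl(t_i+\Re(\bar w_ie^{i\omega})\bigr)\Bigr).
  \]
  The event $\{\xi(0)>0,\ \xi(w_i)>t_i\text{ for all }i\}$ says that a finite
  union of caps is empty. This union is star-shaped, and its radial function
  is $s_1'+(v+o(1))/\kappa$, uniformly in $\omega$. For each $\varepsilon>0$
  and large $r$, the event therefore lies between the two events
  $A(s_1'+(v\pm\varepsilon)/\kappa)$. By Lemma \ref{le:rim}, its conditional
  probability tends to $e^{-\bar v}$.

  Let $(\omega_k,h_k)$ be a Poisson process on $[0,2\pi)\times(0,\infty)$ with
  intensity $d\omega\,dh/(2\pi)$, and
  \[
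  \xi_\infty(w):=\min_k\bigl(h_k-\Re(\bar we^{i\omega_k})\bigr).
  \]
  Then $\dP(\xi_\infty(w_i)>t_i\text{ for all }i)=e^{-\bar v}$. So the finite
  dimensional distributions of $\xi$ converge to those of $\xi_\infty$. By the
  Lipschitz bound and Skorokhod's representation theorem, we may assume that
  $\xi\to\xi_\infty$ locally uniformly, almost surely.

  \emph{Step 2: localization.} Almost surely there is $K$ such that
  $\xi_\infty<-1$ on $\{|w|\geq K\}$. Suppose that a point $y$ of the chart with
  $K/\kappa\leq|y|\leq2$ belongs to $V_{s_1}$. Let $y'=\lambda y$ be the point
  of the segment $[0,y]$ with $|y'|=K/\kappa$. Every particle $z$ satisfies
  \[
  |z-y'|^2=(1-\lambda)|z|^2+\lambda|z-y|^2-\lambda(1-\lambda)|y|^2\geq s_1^2-2K/\kappa.
  \]
  Hence $\xi(\kappa y')\geq-O(K/r)-O(\kappa r^3/n)$. For large $r$ this
  contradicts the convergence of $\xi$ on the circle $|w|=K$. So
  $V_{s_1}\cap B(x,1)$ is eventually contained in $\{|y|<K/\kappa\}$.

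  \emph{Step 3: the constant.} The lines $\{\Re(\bar we^{i\omega_k})=h_k\}$
  form a stationary isotropic Poisson line process. The set
  $Z:=\{\xi_\infty>0\}$ is the cell containing the origin, its inradius is
  $\max\xi_\infty$, and $\{\xi_\infty=0\}=\partial Z$ has zero area. By
  stationarity, for $u>0$, the quantity $\dE[\IND_{\max\xi_\infty>u}/|Z|]$ is
  the mean number per unit area of cells with inradius greater than $u$. This
  number is classical \cite{Mil}, and can be computed as follows.

  Each such cell has a unique lowest point at distance at least $u$ from its
  sides. Each pair of lines provides exactly one candidate, the lowest corner
  of the upper wedge shrunk by $u$. The candidates have intensity
  \[
  \frac12\,\frac1{(2\pi)^2}\int_0^\pi\!\!\int_0^\pi|\sin(\omega-\omega')|\,d\omega\,d\omega'
  =\frac1{4\pi}.
  \]
  A candidate is retained when no other line passes within distance $u$ of it,
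  which has probability $e^{-u}$. Thus
  \[
  \dE\bigl[\IND_{\max\xi_\infty>u}/|Z|\bigr]=\frac{e^{-u}}{4\pi}.
  \]
  This is continuous in $u$, so $\max\xi_\infty\neq1$ almost surely. Steps 1
  and 2 now give $F_x/\kappa^2\to\IND_{\max\xi_\infty>1}/|Z|$ almost surely,
  and bounded convergence ends the proof.
\end{proof}

\section{Proof of Theorem \ref{th:ginibre}}\label{se:ginibre}

We go from the sphere to the infinite Ginibre process, and from there to finite
matrices. For $\beta=2$, the gas \eqref{eq:chart} is determinantal with kernel
\[
\frac1\pi\,\frac{(1+z\bar w/n)^{n-1}}{\bigl((1+|z|^2/n)(1+|w|^2/n)\bigr)^{(n+1)/2}}
\]
with respect to the Lebesgue measure. As $n\to\infty$, this converges locally
uniformly to the kernel
$K_\infty(z,w):=\pi^{-1}e^{z\bar w-|z|^2/2-|w|^2/2}$ of the infinite Ginibre
process $X_\infty$. The point processes therefore converge in distribution. By
Kostlan's identity \cite{Kos}, the squared moduli of $X_\infty$ are distributed
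as a set of independent $\mathrm{Gamma}(k,1)$ variables, $k\geq1$. Hence $H(s)$
converges to
\[
H_\infty(s):=\prod_{k=1}^\infty\Bigl(e^{-s^2}\sum_{j=0}^{k-1}\frac{s^{2j}}{j!}\Bigr),
\]
which is continuous and strictly decreasing.

Let $R_m^\infty$ be defined like $R_m$, with $X_\infty$ in place of the
eigenvalues. Fix a large $m$, take the window $W=\{|z|<a\sqrt m\}$ in a chart
of $\dS_n$, and let $n\to\infty$. Then $|W|\to\pi a^2m$, $\kappa\to r_m^3$,
$b\to b_m$, and $R_W\to R_m^\infty$ in distribution. We can thus choose
$n=n(m)\geq m$ such that the laws of $\kappa(R_W-b)$ and
$r_m^3(R^\infty_m-b_m)$ are at Lévy distance at most $1/m$. Along this
sequence, $|W|$ is of order $m$ and the $3$-neighborhood of $\partial W$ has
area $O(\sqrt m)$. Theorem \ref{th:main} applies, and shows that
$r_m^3(R_m^\infty-b_m)$ converges to the Gumbel law and that $b_m\sim r_m$.

The set $X_m$ of the eigenvalues is determinantal with kernel
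\[
K_m(z,w):=\frac1\pi\,e^{-|z|^2/2-|w|^2/2}\sum_{k=0}^{m-1}\frac{(z\bar w)^k}{k!},
\]
and $K_m\leq K_\infty$ as operators. Goldman \cite[Theorem 3]{Gol} proved that
two determinantal processes with ordered Hermitian kernels can be coupled so
that one contains the other. Take such a coupling with $X_m\subset X_\infty$,
and fix $a<a'<1$. The expected number of points of $X_\infty\setminus X_m$ in
$\{|z|\leq a'\sqrt m\}$ is
\[
\int_0^{a'^2m}e^{-\sigma}\sum_{k\geq m}\frac{\sigma^k}{k!}\,d\sigma,
\]
which is exponentially small in $m$ by the Chernoff bound for the Poisson law.
With probability tending to one, the two configurations thus agree in this disc
and $R_m^\infty<(a'-a)\sqrt m$. On this event $R_m=R_m^\infty$, which proves
the theorem.\qed

\end{document}
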